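\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=30truemm]{geometry}

\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
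\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\title[Growth of Sobolev norms with sublinear dispersion]{Growth of Sobolev norms for cubic Schr\"odinger \\ equations with sublinear dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q55, Secondary: 35B40, 37K55}
\keywords{Fractional Schr\"odinger equation, Majda--McLaughlin--Tabak model, growth of Sobolev norms, resonance, normal form}

\begin{document}

\begin{abstract}
The cubic fractional Schr\"odinger equation with exponent $\alpha$ is the equation $i\partial_tu=|D|^\alpha u\pm|u|^2u$ on the circle. For $0<\alpha<1$, it is a model of wave turbulence due to Majda, McLaughlin and Tabak. We prove that for every $0<\alpha<1$ and every $s>1$, it has smooth solutions whose $H^s$ norm starts arbitrarily small and becomes arbitrarily large. We also show that growth by any fixed factor occurs within a time polynomial in the inverse size of the data.
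\end{abstract}

\maketitle

\section{Introduction}
Let $\TT=\RR/2\pi\ZZ$. For $\alpha>0$, let $|D|^\alpha$ be the operator which multiplies $e^{imx}$ by $|m|^\alpha$. We consider the equation
\begin{equation}\label{Equation-main}
i\partial_t u=|D|^\alpha u+\sigma|u|^2u,\qquad x\in\TT,
\end{equation}
where $\sigma\in\{1,-1\}$. Majda, McLaughlin and Tabak \cite{MMT} introduced a family of equations containing \eqref{Equation-main} to test the theory of wave turbulence in one dimension. The relevant range is $0<\alpha<1$, and $\alpha=1/2$ gives the dispersion of deep water waves. The theory predicts a flow of energy to high frequencies. Following Bourgain \cite{Bourgain}, one measures this flow by the growth of Sobolev norms.

For $\alpha=2$ the equation is integrable, and small solutions remain small in $H^s$ for every $s\in\mathbb{N}$. For $\alpha=1$ there is no dispersion. In this case G\'erard and Grellier \cite{GerardGrellier} found small solutions which grow by an arbitrarily large factor, and Chen \cite{ChenHalfWave} recently constructed unbounded solutions. Both works rest on the Szeg\H{o} equation. For $0<\alpha<1$, norm inflation is known at low regularity, where the equation is ill-posed; see \cite{OhWang}. To our knowledge, however, it was not known for a single $\alpha\in(0,1)$ whether small solutions remain small in high Sobolev norms.

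We show that they need not, for any such $\alpha$.

\begin{theorem}\label{Theorem-growth}
Let $0<\alpha<1$, $\sigma\in\{1,-1\}$, and $s>1$. For all $\epsilon,M>0$, there exist $T>0$ and a solution $u\in C^\infty([0,T]\times\TT)$ of \eqref{Equation-main} such that
\[
\|u(0)\|_{H^s}\leq\epsilon,\qquad \|u(T)\|_{H^s}\geq M,\qquad \sup_{[0,T]\times\TT}|u|\leq\epsilon.
\]
\end{theorem}

In particular, the zero solution is Lyapunov unstable in $H^s$, and no conserved quantity which is bounded near zero controls this norm. If the factor of growth is fixed, then we can also bound the time.

\begin{theorem}\label{Theorem-time}
Let $\alpha,\sigma,s$ be as in Theorem~\ref{Theorem-growth}, and let $M,\kappa>0$. For every sufficiently small $\epsilon>0$, there exist $T>0$ and a solution $u\in C^\infty([0,T]\times\TT)$ of \eqref{Equation-main} such that
\[
\|u(0)\|_{H^s}\leq\epsilon,\qquad \|u(T)\|_{H^s}\geq M\epsilon,\qquad T\leq\epsilon^{-2-4s/(1-\alpha)-\kappa}.
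\]
\end{theorem}

Let us compare these theorems with results on other equations. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth from small to large $H^s$ norm, also for $s>1$, for the usual cubic Schr\"odinger equation on $\TT^2$. Guardia and Kaloshin \cite{GuardiaKaloshin} estimated the time, and Chen \cite{ChenTorus} constructed unbounded solutions. The closest result for sublinear dispersion is due to Maspero and Murgante \cite{MasperoMurgante}. They proved growth from small to large norm for $\partial_tu=-i|D|^\alpha u+|u|^2\partial_xu$ with $0<\alpha<1$ and large $s$; see also \cite{LMMT} for water waves with constant vorticity. There the growth is driven by a nonlinear transport term, which \eqref{Equation-main} does not have.

The construction in \cite{CKSTT} uses the abundance of exact resonances on $\ZZ^2$. For \eqref{Equation-main}, the corresponding equations are
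\begin{equation}\label{Equation-resonance}
m_1+m_2=m_3+m_4,\qquad |m_1|^\alpha+|m_2|^\alpha=|m_3|^\alpha+|m_4|^\alpha.
\end{equation}
For all but countably many $\alpha$, they have only trivial integer solutions. We therefore start from a chain of real solutions, dilate it by a large number $N$, and pass to nearby integers. This leaves errors of about $N^{\alpha-1}$ in the second equation, far larger than the rate $N^{-2s}$ at which the modes interact. We cancel each error exactly by adding a pair of low modes $\pm k_j$. Such a pair acts as a potential whose time frequency depends continuously on its two amplitudes.

Thirouin \cite{Thirouin} proved polynomial upper bounds for the Sobolev norms when $\sigma=1$ and $\alpha\in(2/3,1)\cup(1,2)$, and asked the following.

\begin{question}[{\cite[Section~1]{Thirouin}}]\label{Question-unbounded}
Does \eqref{Equation-main} with $\sigma=1$ have a smooth global solution which is unbounded in some $H^s$?
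\end{question}

By Theorem~\ref{Theorem-growth}, no bound holds uniformly on a ball around zero in $H^s$ when $0<\alpha<1$ and $s>1$. Since our data depend on $M$, Question~\ref{Question-unbounded} itself remains open in this range.

Section~\ref{Section-preparations} collects a normal form and three elementary tools. In Section~\ref{Section-frequencies}, we choose the frequencies and study a finite-dimensional model. In Section~\ref{Section-dynamics}, we construct solutions which follow this model. Both theorems are deduced in Section~\ref{Section-proofs}.

\begin{notation}
We identify $u=\sum_mu_me^{imx}$ with the sequence $(u_m)$, and put $\|u\|_{H^s}^2=\sum_m(1+m^2)^s|u_m|^2$ and $\|u\|_{\ell^1}=\sum_m|u_m|$. Let $\omega_m=|m|^\alpha$. For an integer vector $\ell$, let $|\ell|=\sum_j|\ell_j|$. Integrals over tori are taken with respect to the Haar probability measure. We write $f\ll g$ for $f=O(g)$, and $f\asymp g$ for $f\ll g\ll f$.
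\end{notation}

\section{Preparations}\label{Section-preparations}

The equation \eqref{Equation-main} preserves the space of sequences supported on odd integers. From now on, \emph{all Fourier indices $m$ are odd}. Define
\[
H_2=\sum_m\omega_m|u_m|^2,\qquad
H_4=\frac{\sigma}{2}\sum_{m_1+m_2=m_3+m_4}u_{m_1}u_{m_2}\bar u_{m_3}\bar u_{m_4}-\sigma\|u\|_{L^2}^4.
\]
If $u$ solves
\begin{equation}\label{Equation-gauged}
i\dot u=\partial_{\bar u}(H_2+H_4),
\end{equation}
then $\|u\|_{L^2}$ is constant and $\exp(-2i\sigma\|u\|_{L^2}^2t)u$ solves \eqref{Equation-main}. Thus it is enough to treat \eqref{Equation-gauged}.

By a \textit{monomial} of degree $2p$, we mean a product $z_{m_1}\cdots z_{m_p}\bar z_{m_{p+1}}\cdots\bar z_{m_{2p}}$ with $\sum_j\pm m_j=0$. Here a factor $z_m$ has sign $+$, and a factor $\bar z_m$ has sign $-$. The monomial is \textit{$\gamma$-resonant} if $|\sum_j\pm\omega_{m_j}|\leq\gamma$. We use the following version of the Birkhoff normal form; compare \cite{BambusiGrebert}.

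\begin{lemma}\label{Lemma-normal_form}
Let $r\geq2$ be an integer. There is $c=c(r)>0$ such that for every $0<\gamma\leq1$, we can find a real polynomial $Z=Z_4+Z_6+\cdots+Z_{2r}$ and maps $\Phi,\cR$ on $\{\|z\|_{\ell^1}<c\gamma^{1/2}\}$ with the following properties.
\begin{itemize}
\item[(i)] $Z_{2p}$ is a sum of $\gamma$-resonant monomials of degree $2p$ with coefficients $O_r(\gamma^{2-p})$, and $Z_4$ is the $\gamma$-resonant part of $H_4$.
\item[(ii)] Let $B=\ell^1$, or $B=H^\tau$ with $\tau\geq0$. Then $\Phi$ and $\cR$ are smooth in $\ell^1\cap B$, and
\[
\|\Phi(z)-z\|_B\ll_{r,B}\gamma^{-1}\|z\|_{\ell^1}^2\|z\|_B,\qquad
\|\cR(z)\|_B\ll_{r,B}\gamma^{1-r}\|z\|_{\ell^1}^{2r}\|z\|_B.
\]
\item[(iii)] $\Phi$ maps every $H^1$ solution of
\begin{equation}\label{Equation-normal_form}
i\dot z=\partial_{\bar z}(H_2+Z)+\cR(z)
\end{equation}
to a solution of \eqref{Equation-gauged}.
\end{itemize}
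\end{lemma}

\begin{proof}
Rescaling $u$ by $\gamma^{1/2}$ and time by $\gamma^{-1}$ replaces $\omega_m$ with $\omega_m/\gamma$. So it suffices to treat $\gamma=1$ with constants independent of the frequencies.

Let $\cP_{2p}$ be the space of real sums of monomials of degree $2p$ with bounded coefficients. For $Q\in\cP_{2p}$, Young's inequality gives $\|\partial_{\bar z}Q\|_B\ll\|z\|_{\ell^1}^{2p-2}\|z\|_B$, together with its multilinear version. Hence, for $p\geq2$, the flow $\Psi$ of $Q$ exists up to time $1$ on a small ball in $\ell^1$, and
\[
\|\Psi(z)-z\|_B\ll\|z\|_{\ell^1}^2\|z\|_B,\qquad
\|d\Psi(z)^{\pm1}v\|_B\ll\|v\|_B+\|z\|_{\ell^1}\|z\|_B\|v\|_{\ell^1}.
\]
The Poisson bracket maps $\cP_{2p}\times\cP_{2q}$ to $\cP_{2p+2q-2}$, because the contracted index is determined by the others.

For $p=2,\ldots,r$ in turn, choose $\chi\in\cP_{2p}$ whose bracket with $H_2$ cancels the non-resonant terms of degree $2p$. This only requires division by numbers of modulus greater than $1$. Compose the Hamiltonian with the time-one flow of $\chi$, and let $\Phi$ be the composition of these flows. By Taylor's formula, the final Hamiltonian is $H_2+Z$ plus finitely many remainders. Each is an element of some $\cP_{2q}$, $q>r$, composed with such flows and possibly integrated over a time parameter. The estimates above bound their vector field $\cR$.
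\end{proof}

\begin{lemma}\label{Lemma-independence}
Let $0<\alpha<1$, and let $f_1,\ldots,f_n$ be non-zero, pairwise non-proportional real linear forms. Then $|f_1|^\alpha,\ldots,|f_n|^\alpha$ are linearly independent on every non-empty open set.
\end{lemma}

\begin{proof}
On a generic line through a generic point, these functions are non-zero multiples of $(1+b_jt)^\alpha$ with distinct $b_j$. As $\binom{\alpha}{k}\neq0$ for all $k$, their Taylor coefficients form a Vandermonde matrix up to non-zero factors.
\end{proof}

\begin{lemma}\label{Lemma-integers}
Let $U\subset\RR^G$ be a closed ball and let $f\in C^2(U)$. Suppose that $\partial_v^2f$ has no zero in $U$ for some $v\in\ZZ^G$. Then, as $K\to\infty$, there are only $o(K^G)$ points $k\in KU\cap\ZZ^G$ such that $Kf(k/K)$ is within $K^{-2}$ of an integer.
\end{lemma}

\begin{proof}
Fix $n\in\mathbb{N}$. Suppose that $k+t_1v$, $k+t_2v$, $k+t_3v$ are such points, where $t_1<t_2<t_3\leq t_1+n$ are integers. Put $F(t)=Kf((k+tv)/K)$. The number
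\[
(t_3-t_2)F(t_1)-(t_3-t_1)F(t_2)+(t_2-t_1)F(t_3)
\]
is within $2nK^{-2}$ of an integer. Its modulus is $\asymp_nK^{-1}$, since $|F''|\asymp K^{-1}$. This is impossible for large $K$. Thus there are $O(K^G/n)$ such points, and $n$ is arbitrary.
\end{proof}

\begin{lemma}\label{Lemma-diagonalization}
Equip $\mathbb{C}^n$ with a weighted $\ell^1$ norm, and matrices with the operator norm. Let $D$ be a real diagonal matrix whose diagonal entries differ pairwise by at least $\delta$. Let $E$ be Hermitian with $\|E\|\leq\delta/10$. Then there is $V$ with $\|V-1\|\leq3\|E\|/\delta$ such that $D'=V^{-1}(D+E)V$ is real and diagonal. Moreover, $\|D'-D\|\leq2\|E\|$, and $D'$ depends continuously on $(D,E)$.
\end{lemma}

\begin{proof}
We look for $V=1+W$ with $\diag W=0$, and put $D'=D+\diag(EV)$. The equation $(D+E)V=VD'$ reads
\[
DW-WD=W\diag(EV)-(EV-\diag(EV)).
\]
The norm is monotone in the moduli of the entries, so inverting the left-hand side costs at most a factor $\delta^{-1}$. We obtain a contraction of the ball $\|W\|\leq3\|E\|/\delta$. The entries of $D'$ are real because they are the eigenvalues of $D+E$.
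\end{proof}

\section{Lemmas I}\label{Section-frequencies}

Throughout Sections~\ref{Section-frequencies} and \ref{Section-dynamics}, we fix $\alpha,\sigma,s$ as in Theorem~\ref{Theorem-growth}, a number $G\in\mathbb{N}$, and an integer $r\geq10(2s+3)/(1-\alpha)$. Implied constants may depend on them unless we say otherwise. For a sufficiently large real number $N$, put
\[
h=N^{\alpha-1},\qquad L=\lceil\log^2N\rceil,\qquad K=L^{4G},\qquad\gamma=K^{-7}.
\]
We write $\tO(f)$ for $O(f\log^CN)$ with some constant $C$. Thus $L$, $K$, and $\gamma^{-1}$ are $\tO(1)$.

Let $\cA$ consist of the $3G+1$ labels $0,1,\ldots,G$ and $j^+,j^-$ $(1\leq j\leq G)$. Let $(\delta_a)$ be the standard basis of $\ZZ^{\cA}$, and let $\Lambda$ be the subgroup generated by
\[
\nu^j=\delta_{j-1}+\delta_{j^+}-\delta_j-\delta_{j^-}\qquad(1\leq j\leq G).
\]
For real numbers $(\xi_a)_{a\in\cA}$ and $\nu\in\ZZ^{\cA}$, put $\xi(\nu)=\sum_a\nu_a\xi_a$ and $\eta(\nu)=\sum_a\nu_a|\xi_a|^\alpha$. We first construct a chain of real solutions of \eqref{Equation-resonance} with no further resonances.

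\begin{lemma}\label{Lemma-chain}
There are distinct non-zero real numbers $\xi_a$ $(a\in\cA)$ such that
\begin{itemize}
\item[(i)] $1\leq\xi_0\leq2$, and $\xi_j\geq j$ and $|\xi_{j^\pm}|\leq2$ for $1\leq j\leq G$;
\item[(ii)] $\xi(\nu)=\eta(\nu)=0$ for all $\nu\in\Lambda$;
\item[(iii)] if $\eta(\nu)=|\xi(\nu)|^\alpha$, then $\nu\in\Lambda$ or $\nu\in\delta_a+\Lambda$ for some $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Take parameters $\xi_0,d_1,\ldots,d_G>0$, and put $\xi_j=\xi_{j-1}+d_j$. On $[d_j/2,d_j]$, the function $p^\alpha-(d_j-p)^\alpha$ of $p$ increases from $0$ to $d_j^\alpha$. Since $0<\xi_j^\alpha-\xi_{j-1}^\alpha<d_j^\alpha$, there is a unique $p_j\in(d_j/2,d_j)$ with
\[
p_j^\alpha-(d_j-p_j)^\alpha=\xi_j^\alpha-\xi_{j-1}^\alpha.
\]
Put $\xi_{j^+}=p_j$ and $\xi_{j^-}=p_j-d_j$. Then (ii) holds. The function $p_j$ is analytic and homogeneous of degree one in $(\xi_{j-1},d_j)$, and $p_j/d_j\to1/2$ as $d_j\to0$. No two of the functions $\xi_a$ coincide identically. We claim that almost every parameter in $[1,2]^{G+1}$ has the required properties.

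Fix $\nu$, and suppose that $\eta(\nu)=|\xi(\nu)|^\alpha$ on a set of positive measure. Then
\begin{equation}\label{Equation-identity}
|\eta(\nu)|=|\xi(\nu)|^\alpha\quad\text{for all parameters.}
\end{equation}
This is clear if $\xi(\nu)$ vanishes identically. Otherwise the identity holds on an open set where $\xi(\nu)\neq0$, and we continue it along lines starting there. If it holds for $t<t_0$, and the two functions vanish at $t_0$ to orders $n$ and $n'$ respectively, then $n=\alpha n'$. After division by $|t-t_0|^n$, both sides are analytic near $t_0$. This proves \eqref{Equation-identity}.

Modulo $\Lambda$, we may assume that $\nu=\sum_jm_j\delta_j+\sum_jb_j\delta_{j^+}$. If all $b_j$ vanish, then Lemma~\ref{Lemma-independence} gives $\nu=m\delta_j$ with $|m|=|m|^\alpha$, so $m\in\{0,\pm1\}$.

Suppose that $b_j\neq0$. As $d_j\to0$, we have
\[
\eta(\nu)=\eta^0+b_j(d_j/2)^\alpha+o(d_j^\alpha),\qquad\xi(\nu)=\xi^0+O(d_j),
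\]
where $\eta^0,\xi^0$ are functions of the other parameters. By \eqref{Equation-identity}, both vanish identically. Expanding $\eta^0$ in the same way as $d_n\to0$, we get $b_n=0$ for $n\neq j$. Then $\xi^0=0$ gives $m_{j-1}+m_j=0$, and $m_n=0$ for all other $n$. So modulo $\Lambda$, the vector $\nu$ is a combination of $\delta_{j^+}$ and $\delta_{j^-}$. The pair $(\xi_{j^+},\xi_{j^-})$ covers an open cone, because $p_j/d_j$ is not constant. Lemma~\ref{Lemma-independence} now shows that $\nu$ is congruent to $0$, $\pm\delta_{j^+}$, or $\pm\delta_{j^-}$.

Finally, $\nu\in-\delta_a+\Lambda$ is impossible since it gives $\eta(\nu)<0$. As there are countably many $\nu$, the claim follows.
\end{proof}

Fix such $\xi_a$. The group velocities $c_a=\alpha\sgn(\xi_a)|\xi_a|^{\alpha-1}$ are distinct. For a small $\rho>0$ and $1\leq j\leq G$, put
\[
v_j=c_{j^+}-\rho,\qquad\beta^0_{a,j}=\frac{\sigma\rho}{c_a-v_j}.
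\]
For any real array $\beta=(\beta_{a,j})$, define the real numbers
\begin{equation}\label{Equation-g}
g_j(\beta)=2\int_{\TT^G}\exp\Big(iX_j-i\sum_{a\in\cA}\sum_{n=1}^G\nu^j_a\beta_{a,n}\sin X_n\Big)\,dX.
\end{equation}
We have $\beta^0_{j^+,j}=\sigma$, and all the other entries of $\beta^0$ tend to $0$ with $\rho$. Hence $|g_j(\beta^0)|\to2J_1(1)=0.88\ldots$, where $J_1$ is the Bessel function. We fix $\rho$, independently of $N$, so that $c_a\neq v_j$ and $1/2<|g_j(\beta^0)|<1$ for all $a$ and $j$.

We next choose the low modes. For $k\in\mathbb{N}^G$ and $\mu\in\ZZ^G$, write $\omega(\mu)=\sum_j\mu_jk_j^\alpha$ and $\cT=\{\pm k_1,\ldots,\pm k_G\}$. Let $e_1,\ldots,e_G$ be the standard basis of $\ZZ^G$.

\begin{lemma}\label{Lemma-low_modes}
There are positive odd integers $k_1,\ldots,k_G\asymp K$ such that the following hold for all $\mu,\mu'\in\ZZ^G$ with $|\mu|,|\mu'|\leq2r$ and all odd $m,m'$:
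\begin{itemize}
\item[(C1)] if $|\omega(\mu)|\leq2\gamma$, then $\mu=0$;
\item[(C2)] if $\sum_j\mu_j=1$ and $|\omega_m-\omega(\mu)|\leq2\gamma$, then $m\in\cT$;
\item[(C3)] if $\sum_j\mu_j=2$, $m+m'=\mu'\cdot k$, and $|\omega_m+\omega_{m'}-\omega(\mu)|\leq2\gamma$, then $m\in\cT$;
\item[(C4)] if $\ell\in\ZZ^G$ and $0<|\ell|\leq2rL$, then $\ell\cdot k\neq0$, and $|\sum_j\ell_jk_j(c_a-v_j)|\geq K^{1/2}$ for all $a\in\cA$.
\end{itemize}
\end{lemma}

\begin{proof}
We find a closed ball $U\subset(0,\infty)^G$ and an even integer $d$, both independent of $N$, such that all but $o(K^G)$ of the points $k\in KU\cap\ZZ^G$ with $k_1\equiv\cdots\equiv k_G\equiv1\pmod d$ satisfy the conditions. We may shrink $U$, and replace $d$ by a multiple, finitely many times. So we can treat each pair $(\mu,\mu')$ separately. Put $q(x)=\sum_j\mu_jx_j^\alpha$ and $p(x)=\mu'\cdot x$.

\medskip
\textbf{Step~1.} If $\mu\neq0$, we shrink $U$ so that $q$ has no zero in it. This gives (C1). In (C4), each $\ell$ excludes $O(K^{G-1/2})$ points, and there are $O(L^G)=O(K^{1/4})$ vectors $\ell$.

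\medskip
\textbf{Step~2.} The condition (C2) is clear if $\mu=e_j$ or if $q<0$ on $U$. Otherwise $f=q^{1/\alpha}$ is not linear, by Lemma~\ref{Lemma-independence}. Since $f$ is homogeneous of degree one, it is not affine either. After shrinking $U$, we may apply Lemma~\ref{Lemma-integers} to $f$. The hypothesis of (C2) gives $|m|-Kf(k/K)=O(K\gamma)$, so it holds for only $o(K^G)$ points $k$.

\medskip
\textbf{Step~3.} For (C3), put $F(t,x)=|t|^\alpha+|p(x)-t|^\alpha-q(x)$. Away from the points $t=0,\ p(x)/2,\ p(x)$, this function is analytic and $\partial_tF\neq0$.

Suppose that $F$ vanishes at one of these points for all $x$ in an open set. By Lemma~\ref{Lemma-independence}, we then have $q=2x_j^\alpha$ and $p=\mu'_jx_j$ for some $j$. So $F=x_j^\alpha\psi(t/x_j)$, where $\psi$ has finitely many zeros $\tau_0$, and $|\psi(\tau)|\gg|\tau-\tau_0|^2$ near each of them. In the other case, we shrink $U$ so that $F$ never vanishes at these points, and apply the implicit function theorem. In both cases the zeros of $F(\cdot,x)$ are given by finitely many analytic functions $f(x)$, homogeneous of degree one. By compactness, $|F(t,x)|\leq2\gamma$ implies $|t-f(x)|\ll\gamma^{1/2}$ for one of them. Hence the hypothesis of (C3) gives
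\begin{equation}\label{Inequality-root}
|m-Kf(k/K)|\leq K^{-2}.
\end{equation}

If $f$ is not linear, then we apply Lemma~\ref{Lemma-integers} as in Step~2. If $f$ is linear, then we apply Lemma~\ref{Lemma-independence} to $|f|^\alpha+|p-f|^\alpha=q$. It gives $f=\tau x_j$ and $p-f=\tau'x_{j'}$ for some $j,j'$, where $|\tau|^\alpha+|\tau'|^\alpha=2$. For irrational $\tau$, the inequality \eqref{Inequality-root} holds for $o(K^G)$ points by equidistribution. For rational $\tau\notin\ZZ$, it never holds once $d\tau\in\ZZ$. For $\tau\in\ZZ$, we have $\tau'\in\ZZ$, $m=\tau k_j$, and $m'=\tau'k_{j'}$. Since $m$ and $m'$ are odd, $\tau\tau'\neq0$. Therefore $|\tau|=|\tau'|=1$, and $m\in\cT$.
\end{proof}

Fix such $k$, and choose odd integers $n_a$ with
\[
n_j=N\xi_j+O(1),\quad n_{j^+}=N\xi_{j^+}-\frac{2\rho k_j}{c_{j^+}-c_{j^-}}+O(1),\quad n_{j^-}=n_{j-1}+n_{j^+}-n_j.
\]
Then $n_a=N\xi_a+O(K)$. For $m=N\xi_a+\tO(1)$, Taylor's formula gives
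\begin{equation}\label{Equation-Taylor}
\omega_m=N^\alpha|\xi_a|^\alpha+c_ah(m-N\xi_a)+\tO(h/N).
\end{equation}
It follows that
\begin{equation}\label{Equation-mismatch}
\sum_a\nu^j_an_a=0,\qquad\sum_a\nu^j_a\omega_{n_a}=-2\rho k_jh+O(h).
\end{equation}

We call $\{n_a+2\ell\cdot k\colon\ell\in\ZZ^G,\ |\ell|\leq L\}$ the $a$-th \textit{window}. The windows are disjoint, and by (C4) each of their elements determines its pair $(a,\ell)$. An index is \textit{low} if it belongs to $\cT$. It is \textit{outer} if it is neither low nor in a window. We use the same words for the factors of a monomial.

\begin{lemma}\label{Lemma-monomials}
Consider a $\gamma$-resonant monomial of degree at most $2r$. Counting factors with their signs, let $\nu_a$ be the number of factors in the $a$-th window, and $\mu_j^\pm$ the number with index $\pm k_j$. Let $\ell^*$ be the signed sum of the vectors $\ell$ of its window factors.
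\begin{itemize}
\item[(i)] If it has no outer factor, then $\nu\in\Lambda$ and $\mu^+=-\mu^-=-\ell^*$.
\item[(ii)] If it has exactly one outer factor, then it has a window factor with $|\ell|\geq L/(2r)$.
\item[(iii)] The number of its factors which are not low is never one. If it is two, then these factors have opposite signs. If it is three, then all three are outer.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\mu=\mu^++\mu^-$. The window factors contribute $N\xi(\nu)+\tO(1)$ to the signed sum of the indices, and $N^\alpha\eta(\nu)+\tO(h)$ to that of the frequencies. The low factors contribute $\tO(1)$ and $\omega(\mu)=\tO(1)$, respectively. Note that $\nu$ lies in a finite set independent of $N$.

In (i), we get $\xi(\nu)=\eta(\nu)=0$, so $\nu\in\Lambda$ by Lemma~\ref{Lemma-chain}. Then $|\omega(\mu)|\leq2\gamma$, and (C1) gives $\mu=0$. By \eqref{Equation-mismatch}, we have $(\ell^*+\mu^+)\cdot k=0$, and (C4) gives $\ell^*+\mu^+=0$.

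In (ii), we may assume by conjugation that the outer factor is $\bar z_m$. Then $m=N\xi(\nu)+\tO(1)$ and $\omega_m=N^\alpha\eta(\nu)+\tO(1)$, so $\eta(\nu)=|\xi(\nu)|^\alpha$. If $\nu\in\Lambda$, then $\sum_j\mu_j=1$ and $|\omega_m-\omega(\mu)|\leq2\gamma$, contrary to (C2). Thus $\nu\in\delta_a+\Lambda$ for some $a$. Now $\omega_m=N^\alpha\eta(\nu)+\tO(h)$, so $\mu=0$ and $m=n_a+2(\ell^*+\mu^+)\cdot k$. Since $m$ is outer, $|\ell^*+\mu^+|>L$. This implies the claim.

In (iii), the first two claims follow from (C2) and (C3). Suppose that exactly three factors are not low, and that one of them is in a window. Let $x_1\geq x_2\geq x_3$ be the moduli of their indices. Then $x_1\gg N$, and whatever the signs are,
\[
x_1\leq x_2+x_3+\tO(1),\qquad x_2^\alpha+x_3^\alpha-x_1^\alpha\leq\tO(1).
\]
Since $x_2^\alpha+x_3^\alpha-(x_2+x_3)^\alpha\geq(2-2^\alpha)x_3^\alpha$, we obtain $x_3=\tO(1)$. Hence $x_1-x_2=\tO(1)$ and $x_1^\alpha-x_2^\alpha=\tO(h)$. By resonance, the two largest factors have opposite signs. The third factor then violates (C2).
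\end{proof}

The last lemma of this section concerns the Hamiltonian
\begin{equation}\label{Equation-model}
\cH(b)=-\frac12\sum_{a\in\cA}|b_a|^4-\sum_{j=1}^G|b_{j^+}|^4+2\sum_{j=1}^Gg_j\re(b_{j-1}b_{j^+}\bar b_j\bar b_{j^-})
\end{equation}
on $\mathbb{C}^{\cA}$, where the $g_j$ are real and $1/2\leq|g_j|\leq1$. The modes $j^\pm$ will drive a unit mass along the modes $0,1,\ldots,G$.

\begin{lemma}\label{Lemma-model}
There are absolute constants $C_0\geq1$ and $t_0\in(0,1]$ such that $i\dot b=\sigma\partial_{\bar b}\cH$ has a global solution with $b_1(0)=\cdots=b_G(0)=0$ and
\[
\sum_{a\in\cA}|b_a(t)|^2\leq C_0G^2,\qquad\sum_{j=0}^G|b_j(t)|^2=1,\qquad\sum_{j=0}^Gj|b_j(t_0)|^2\geq\frac G2.
\]
\end{lemma}

\begin{proof}
All implied constants in this proof are absolute. By conjugation, we may assume that $\sigma=1$. Let $\Gamma\geq2$, and define $B_j>0$ by $3g_j^2B_j^2=\Gamma^2j(G+1-j)$. Then $B_j\ll\Gamma G$. Take $b_0(0)=1$, $b_{j^+}(0)=\sqrt{B_j}$, and $b_{j^-}(0)=\sqrt{3B_j}$. Put
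\[
x_j=\sum_{n=j}^G|b_n|^2,\qquad\zeta_j=g_jb_{j^+}\bar b_{j^-},\qquad w_j=\zeta_jb_{j-1}\bar b_j,
\]
with $\zeta_0=\zeta_{G+1}=0$. The equations give $x_0=1$, $\dot x_j=2\im w_j$, $|b_{j^+}|^2=B_j-x_j$, and $|b_{j^-}|^2=3B_j+x_j$. Hence $\sum_a|b_a|^2\ll\Gamma G^2$, and $|\zeta_j|^2=\Gamma^2j(G+1-j)+O(\Gamma G)$. Further,
\[
i\dot b_j=-|b_j|^2b_j+\zeta_jb_{j-1}+\bar\zeta_{j+1}b_{j+1},\qquad
i\dot\zeta_j=4x_j\zeta_j+2g_j^2(B_j+x_j)\bar b_{j-1}b_j.
\]
These identities yield
\[
i\dot w_j=|\zeta_j|^2(|b_j|^2-|b_{j-1}|^2)+\zeta_{j-1}\zeta_jb_{j-2}\bar b_j-\zeta_j\zeta_{j+1}b_{j-1}\bar b_{j+1}+O(\Gamma G|b_{j-1}b_j|).
\]
The two middle terms cancel when we sum over $j$. So $S=\sum_{j=0}^Gj|b_j|^2=\sum_{j=1}^Gx_j$ satisfies
\[
\ddot S=2\sum_{j=0}^G(|\zeta_{j+1}|^2-|\zeta_j|^2)|b_j|^2+O(\Gamma G)=2\Gamma^2(G-2S)+O(\Gamma G).
\]
Since $S(0)=\dot S(0)=0$, we get $S(t_0)=G+O(G/\Gamma)$ for $t_0=\pi/(2\Gamma)$. It remains to let $\Gamma$ be a large absolute constant.
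\end{proof}

\section{Lemmas II}\label{Section-dynamics}

In this section we establish the following.

\begin{proposition}\label{Proposition-main}
There is $C_1\geq1$, depending only on $s$, with the following property. If $N$ is sufficiently large and $N^{-s-1}\leq A\leq N^{-s}$, then \eqref{Equation-gauged} has a smooth solution on an interval $[0,T]$ with $T\leq A^{-2}$ such that $\|u(t)\|_{\ell^1}=\tO(h^{1/2})$ on $[0,T]$, and
\[
\|u(0)\|_{H^s}\leq C_1GAN^s+\tO(h^{1/2}),\qquad\|u(T)\|_{H^s}\geq C_1^{-1}G^sAN^s.
\]
\end{proposition}

\begin{remark}
The scheme of a finite model followed by an approximation argument is that of \cite{CKSTT}. The couplings $\sqrt{j(G+1-j)}$ in Lemma~\ref{Lemma-model} are those of perfect state transfer in spin chains \cite{CDEL}. The action of a pair of opposite low modes on high modes is central to \cite{MasperoMurgante}. Matching a linear frequency mismatch with a nonlinear frequency is known in physics as precession resonance \cite{BQL}. The operator $\cM$ below is a Wannier--Stark operator \cite{Wannier}.
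\end{remark}

Put $R=N^{2s+3}$. We will often use the bounds
\[
A\leq h,\qquad N/R\leq A^2,\qquad h^{-3}\leq R,\qquad h^r\leq R^{-10},\qquad e^{-L/(2r)}\leq R^{-10}.
\]
Let $Z,\Phi,\cR$ be as in Lemma~\ref{Lemma-normal_form}. Write $z_{\pm k_j}=(I_j^\pm)^{1/2}e^{i\theta_j^\pm}$, let $w$ be the outer part of $z$, and define
\begin{gather*}
y_{a,\ell}=z_{n_a+2\ell\cdot k}\,e^{-i\ell\cdot(\theta^+-\theta^-)}\quad(|\ell|\leq L),\\
\cL_j(y)=\sum_{a,\ell}\ell_j|y_{a,\ell}|^2,\qquad P_j^\pm=I_j^\pm\pm\cL_j(y).
\end{gather*}
Put $Y=(y,w)$. As long as no low mode vanishes, $(P,\theta,Y)$ are canonical coordinates: for a Hamiltonian $H$, we have $\dot P=\partial_\theta H$ and $i\dot Y=\partial_{\bar Y}H$. By Lemma~\ref{Lemma-monomials}~(i), the monomials of $Z$ without outer factors do not depend on $\theta$. Let $H_P(y)$ be the value of $H_2+Z$ at $w=0$.

We specify $P$ in terms of a parameter $\Omega\in\RR^G$ by
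\[
\sigma(P_j^--P_j^+)=\Omega_j,\qquad(P_j^+P_j^-)^{1/2}=\rho k_jh/2,\qquad P_j^\pm>0.
\]
The parameter ranges over the cube
\begin{equation}\label{Equation-cube}
|\Omega_j-\Omega_j^0|\leq h\quad(1\leq j\leq G),\qquad\text{where }\ \Omega_j^0=2k_jc_{j^+}h+\sum_a\nu_a^j\omega_{n_a}.
\end{equation}
By \eqref{Equation-mismatch}, we have $\Omega_j=2k_jv_jh+O(h)$. Hence $P_j^\pm\asymp Kh$. Define
\begin{equation}\label{Equation-Delta}
\Delta_{a,j}=2k_jc_ah-\Omega_j=2k_j(c_a-v_j)h+O(h),\qquad
\beta_{a,j}=\frac{2\sigma\rho k_jh}{\Delta_{a,j}}=\beta_{a,j}^0+o(1).
\end{equation}

It is convenient to allow all $\ell\in\ZZ^G$. We use the norm $\|y\|=\sum_{a,\ell}e^{|\ell|}|y_{a,\ell}|$, and let $\Pi$ be the projection to $|\ell|\leq L$. We identify $y_a$ with the function $\sum_\ell y_{a,\ell}e^{i\ell\cdot X}$ on $\TT^G$; the norm is submultiplicative on such functions. We also write $\ell_j$ for the operator $-i\partial/\partial X_j$. Define
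\begin{align*}
(\cM y)_a&=\omega_{n_a}y_a+\sum_j(\Delta_{a,j}\ell_j+2\sigma\rho k_jh\cos X_j)y_a,\\
\cS_j(y)&=2\sum_a\int\cos X_j\,|y_a|^2,\\
W(y)&=\int\Big(\sum_a|y_a|^2\Big)^2-\Big(\int\sum_a|y_a|^2\Big)^2-\frac12\sum_a\int|y_a|^4\\
&\qquad+4\sum_j\re\int y_{j-1}y_{j^+}\bar y_j\bar y_{j^-},\\
Q(y)&=W(y)-\sum_j\cL_j(y)^2+\sum_j\frac{P_j^+-P_j^-}{(P_j^+P_j^-)^{1/2}}\cL_j(y)\cS_j(y).
\end{align*}
The coefficients in the last sum are $O(1)$. We call a matrix \textit{block diagonal} if it does not mix different labels $a$.

\begin{lemma}\label{Lemma-expansion}
For $y=\Pi y$ with $\|y\|\ll A$, we have $\partial_{\bar y}H_P(y)=\Pi\cY(y)$, where
\[
\cY(y)=\cM y+\sigma\partial_{\bar y}Q(y)+\cE\Pi y+F(\Pi y).
\]
Here $\cE$ is a Hermitian block diagonal matrix on the range of $\Pi$ which is continuous in $\Omega$, the map $F$ is smooth, $\|\cE\|=\tO(h^2)$, and $\|F(y)\|=\tO(hA^3)$.
\end{lemma}

\begin{proof}
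A non-zero vector $\nu=\sum_jt_j\nu^j$ satisfies $|\nu|\geq2\sum_j|t_j|+2$. So the only elements of $\Lambda$ with $|\nu|\leq4$ are $0$ and $\pm\nu^j$. Also, every monomial satisfying the conclusion of Lemma~\ref{Lemma-monomials}~(i) is $\gamma$-resonant, because its signed sum of frequencies is $\tO(h)$. Collecting these monomials in $H_4$, we obtain
\[
\sigma Z_4|_{w=0}=-\frac12\sum_j\big((I_j^+)^2+(I_j^-)^2\big)+2\sum_j(I_j^+I_j^-)^{1/2}\cS_j(y)+W(y).
\]
Substitute $I_j^\pm=P_j^\pm\mp\cL_j(y)$ and expand in $y$. By \eqref{Equation-Taylor}, the quadratic part of $H_2+Z_4$ has the matrix $\Pi\cM\Pi$, up to a real diagonal error $\tO(h/N)=\tO(h^2)$. The quartic part is $\sigma Q$. The rest has gradient $\tO(A^5/h)=\tO(hA^3)$.

Now consider $Z_{2p}|_{w=0}$ for $p\geq3$. It has $\tO(1)$ monomials, with coefficients $\tO(1)$. Each has an even number of window factors. Each satisfies $|\ell^*|\leq2r$, so the weight $e^{|\ell|}$ of one factor is bounded by a constant times the product of the other weights. A low factor has size $\tO(h^{1/2})$. Thus the part of $Z_{2p}$ quadratic in $y$ has a matrix of norm $\tO(h^2)$, which is block diagonal because $\nu=0$ for these terms. The terms of higher order have gradient $\tO(hA^3)$.
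\end{proof}

Let $\cU$ be the operator which multiplies $y_a$ by $\exp(-i\sum_j\beta_{a,j}\sin X_j)$. It is unitary on $L^2$, and $\|\cU^{\pm1}\|\ll1$. On the $a$-th block, we have
\begin{equation}\label{Equation-conjugation}
\cU^{-1}\ell_j\cU=\ell_j-\beta_{a,j}\cos X_j.
\end{equation}
Therefore $\cD=\cU^{-1}\cM\cU$ is diagonal, with entries $\omega_{n_a}+\sum_j\Delta_{a,j}\ell_j$. By \eqref{Equation-Delta} and (C4), two entries with the same $a$ and with $|\ell|\leq L$ differ by at least $2hK^{1/2}-O(hL)\geq h$. Applying Lemma~\ref{Lemma-diagonalization} to each block, we find a block diagonal matrix $\cV=1+\tO(h)$ on the range of $\Pi$ such that
\[
\cD'=\cV^{-1}(\cD+\Pi\cU^{-1}\cE\Pi\cU)\cV=\cD+\tO(h^2)
\]
is real and diagonal. Put $\ell(j^+)=e_j$, and $\ell(a)=0$ for the other labels. Let $\lambda_a$ be the entry of $\cD'$ at $(a,\ell(a))$. We can make these frequencies exactly resonant.

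\begin{lemma}\label{Lemma-tuning}
There is $\Omega$ in the cube \eqref{Equation-cube} such that $\sum_a\nu_a^j\lambda_a=0$ for all $j$.
\end{lemma}

\begin{proof}
The function $f_j(\Omega)=\sum_a\nu_a^j\lambda_a$ is continuous, and
\[
f_j(\Omega)=\sum_a\nu_a^j\omega_{n_a}+\Delta_{j^+,j}+\tO(h^2)=\Omega_j^0-\Omega_j+\tO(h^2).
\]
So $\Omega\mapsto\Omega+f(\Omega)$ maps the cube to itself. It has a fixed point by Brouwer's theorem.
\end{proof}

Fix this $\Omega$, and let $P^*$ be the corresponding value of $P$. Put $g_j=g_j(\beta)$. Then $1/2\leq|g_j|\leq1$ by \eqref{Equation-Delta}. Let $b(t)$ be the solution in Lemma~\ref{Lemma-model}.

\begin{lemma}\label{Lemma-approximate_solution}
There is a curve $y^*=\Pi y^*$ on $[0,A^{-2}]$ such that $\|y^*(t)\|\ll A$, and
\[
\|y_a^*(t)\|_{L^2}=A|b_a(A^2t)|+o(A),\qquad\|i\dot y^*-\partial_{\bar y}H_{P^*}(y^*)\|_{\ell^1}\leq R^{-10}.
\]
\end{lemma}

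\begin{proof}
We solve the ordinary differential equation
\begin{equation}\label{Equation-phi}
i\dot\phi=\Pi\cU^{-1}\cY(\cU\phi),\qquad\phi=\Pi\phi,
\end{equation}
and then put $y^*=\Pi\cU\phi$.

\medskip
\textbf{Step~1.} Let $\lambda$ be the operator which multiplies the $a$-th block by $\lambda_a$. By Lemma~\ref{Lemma-tuning}, $Q$ is invariant under $e^{-i\lambda t}$. Substitute $\phi=e^{-i\lambda t}\cV\psi$. As long as $\|\psi\|\ll A$, the equation \eqref{Equation-phi} becomes
\begin{equation}\label{Equation-psi}
i\dot\psi=(\cD'-\lambda)\psi+\cN(\psi)+\tO(hA^3),\qquad\cN(\psi)=\sigma\Pi\cU^{-1}(\partial_{\bar y}Q)(\cU\psi).
\end{equation}
By \eqref{Equation-conjugation}, we can write
\[
\cN(\psi)=\sum_jq_j(\psi)\ell_j\psi+\cN'(\psi),
\]
where the $q_j$ are real quadratic forms and $\cN'$ is a cubic map, all bounded uniformly in $N$ with respect to $\|\cdot\|$.

Let $\Pi_0$ be the projection to the sites $(a,\ell(a))$, and identify its range with $\mathbb{C}^{\cA}$. This range is the kernel of $\cD'-\lambda$, and the other entries of $\cD'-\lambda$ have modulus at least $h/2$. For $b\in\mathbb{C}^{\cA}$, each function $(\cU b)_a$ has constant modulus $|b_a|$. So $\cS_j(\cU b)=0$, and $\cL_j(\cU b)=|b_{j^+}|^2$ by \eqref{Equation-conjugation}. Together with \eqref{Equation-g} and \eqref{Equation-model}, this gives $Q(\cU b)=\cH(b)$. Hence $\Pi_0\cN(b)=\sigma\partial_{\bar b}\cH(b)$.

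\medskip
\textbf{Step~2.} Define
\[
\psi^0(t)=Ab(A^2t),\qquad\psi^1=-(\cD'-\lambda)^{-1}(1-\Pi_0)\cN(\psi^0),\qquad\tilde\psi=\psi^0+\psi^1.
\]
Then $\|\psi^1\|\ll A^3/h\leq hA$, $\|\dot\psi^1\|\ll hA^3$, and $\|\ell_j\tilde\psi\|\ll A$. It follows that $\tilde\psi$ also satisfies an equation of the form \eqref{Equation-psi}. Solve \eqref{Equation-phi} with $\psi(0)=\tilde\psi(0)$, and put $f=\psi-\tilde\psi$. As long as $\|f\|\leq A$, we have
\[
i\dot f=\Big(\cD'-\lambda+\sum_jq_j(\psi)\ell_j\Big)f+O(A^2\|f\|)+\tO(hA^3).
\]
The matrix in parentheses is real and diagonal, so its flow preserves $\|\cdot\|$. Gronwall's inequality gives $\|f\|=\tO(hA)$ for $t\leq A^{-2}$. Thus $\phi$ exists on $[0,A^{-2}]$, and $\|\phi-e^{-i\lambda t}\psi^0\|=\tO(hA)$.

\medskip
\textbf{Step~3.} We use the bound $\|(1-\Pi)y\|_{\ell^1}+\|(1-\Pi)\ell_jy\|_{\ell^1}\leq2Le^{-L}\|y\|$. With Step~2, it gives the first two claims. Next, $\cD\phi$ lies in the range of $\Pi$, and $\|\cU^{-1}\cY(\cU\phi)-\cD\phi\|=\tO(1)$. So $\cU\phi$ solves $i\dot y=\cY(y)$ up to an error $\tO(e^{-L})$ in $\ell^1$. Finally, the diagonal part of $\cM$ commutes with $\Pi$, and hence
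\[
\|\Pi\cY(\cU\phi)-\Pi\cY(\Pi\cU\phi)\|_{\ell^1}=\tO(e^{-L}).
\]
The last claim now follows from Lemma~\ref{Lemma-expansion}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Proposition-main}]
Let $z$ solve \eqref{Equation-normal_form} with the initial data $P=P^*$, $\theta=0$, $y=y^*(0)$, $w=0$. Then $z(0)$ is a trigonometric polynomial. By the estimates of Lemma~\ref{Lemma-normal_form} and its proof, $z$ exists and is smooth as long as $\|z\|_{\ell^1}\leq c\gamma^{1/2}/2$. Put $Y^*=(y^*,0)$ and $E=Y-Y^*$. We index these sequences by the odd integers $m\notin\cT$, and define
\[
\varphi_m=(1+m^2/R^2)^{1/2},\qquad\|E\|_*=\|\varphi E\|_{\ell^2}.
\]
Then $\|E\|_{\ell^1}\ll R^{1/2}\|E\|_*$. Let $[0,T_1]\subseteq[0,A^{-2}]$ be the largest interval on which
\begin{equation}\label{Inequality-bootstrap}
\|E\|_*\leq R^{-5},\qquad|P-P^*|\leq R^{-5}.
\end{equation}
On this interval $I_j^\pm\asymp Kh$, and $\|z\|_{\ell^1}+\|z\|_*=\tO(h^{1/2})$. We apply Lemma~\ref{Lemma-normal_form}~(ii) with $B=H^0$ and $B=H^1$. It shows that $\cR$ contributes $\tO(R^{-10})$ to $\dot P$, and the same to $\dot Y$ in the norm $\|\cdot\|_*$. We now improve both bounds in \eqref{Inequality-bootstrap}.

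\medskip
\textbf{Step~1.} Only the monomials with an outer factor depend on $\theta$. Those with at least two contribute $\tO(\|E\|_{\ell^1}^2)$ to $\partial_\theta Z$. By Lemma~\ref{Lemma-monomials}~(ii), those with exactly one contribute $\tO(\|E\|_{\ell^1}(\|E\|_{\ell^1}+e^{-L/(2r)}))$. Hence $\dot P=\tO(R^{-9})$. Since $T_1\leq R$, we get
\begin{equation}\label{Inequality-P}
|P-P^*|=\tO(R^{-8}).
\end{equation}

\medskip
\textbf{Step~2.} Consider $\partial_{\bar Y}(H_2+Z)$ at the point $(P^*,\theta(t),Y^*(t))$. Its window part is $\partial_{\bar y}H_{P^*}(y^*)$. Its outer part is supported on $|m|\ll N$, and has norm $\tO(e^{-L/(2r)})$ by Lemma~\ref{Lemma-monomials}~(ii). So it equals $i\dot Y^*+\tO(R^{-10})$ by Lemma~\ref{Lemma-approximate_solution}.

We expand $\partial_{\bar Y}Z$ around this point, with $\theta$ fixed. Each derivative of a square root $(I_j^\pm)^{1/2}$ costs at most $h^{-1}$. By Young's inequality and \eqref{Inequality-P}, the terms other than the one linear in $E$ contribute
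\[
\tO\big(h^{-3}(|P-P^*|+\|E\|_{\ell^1}\|E\|_*)\big)=\tO(R^{-7})
\]
to the difference. Therefore, in the norm $\|\cdot\|_*$,
\begin{equation}\label{Equation-error}
i\dot E=\omega E+\cB E+\cC\bar E+\tO(R^{-7}),
\end{equation}
where $\cB_{mm'}=\partial_{\bar Y_m}\partial_{Y_{m'}}Z$ and $\cC_{mm'}=\partial_{\bar Y_m}\partial_{\bar Y_{m'}}Z$ are evaluated at the same point. The matrix $\cB$ is Hermitian and $\cC$ is symmetric. Since $Y^*$ is supported on $|m|\ll N$, the entries of both vanish unless $\big||m|-|m'|\big|\ll N$.

\medskip
\textbf{Step~3.} We claim that the absolute row sums of $\cB$ are $O(1)$, and those of $\cC$ are $O(A^2)$. Regard $Z$ as a function $\widetilde Z$ of $(I,\theta,Y)$, and use the chain rule with $I_j^\pm=P_j^\pm\mp\cL_j(y)$. The vector $\partial_{\bar Y}I_j^\pm=\mp\ell_jy^*$ has $\ell^1$ norm $O(A)$. Also, $\partial_{\bar Y}^2I_j^\pm=0$, and $\partial_{\bar Y}\partial_YI_j^\pm$ is diagonal with entries $O(L)$.

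At our point, the low modes have $\ell^1$ norm $O((Kh)^{1/2})$, and $\|Y^*\|_{\ell^1}\ll A$. A derivative in $I$ costs $O((Kh)^{-1})$. Compared with $Z_4$, the terms $Z_{2p}$ with $p\geq3$ gain a factor $\tO(h)$. Thus
\[
\partial_I\widetilde Z=\tO(h),\qquad\partial_I^2\widetilde Z=O(1),\qquad\|\partial_I\partial_{\bar Y}\widetilde Z\|_{\ell^1}\ll A,
\]
and $\partial_{\bar Y}\partial_Y\widetilde Z$ has row sums $\tO(h)$. For the third bound we used Lemma~\ref{Lemma-monomials}~(iii), by which every term of $\partial_{\bar Y}\widetilde Z$ retains a factor of $Y^*$.

Finally, a monomial which contributes to $\partial_{\bar Y}^2\widetilde Z$ has two factors of the same sign which are not low, and its other factors are low or in windows. By Lemma~\ref{Lemma-monomials}~(iii), at least two of these other factors are in windows. So $\partial_{\bar Y}^2\widetilde Z$ has row sums $O(A^2)$. The claim follows.

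\medskip
\textbf{Step~4.} Multiply \eqref{Equation-error} by $\varphi^2\bar E$, sum over $m$, and take the imaginary part. The term $\omega E$ drops out. The Hermitian matrix $\cB$ contributes only through its commutator with $\varphi$. Since $|\varphi_m-\varphi_{m'}|\ll N/R\leq A^2$ on the supports of $\cB$ and $\cC$, Schur's test gives
\[
\frac{d}{dt}\|E\|_*^2\leq O(A^2)\|E\|_*^2+\tO(R^{-7})\|E\|_*.
\]
As $E(0)=0$ and $T_1\leq A^{-2}\leq R$, we obtain $\|E\|_*=\tO(R^{-6})$. This and \eqref{Inequality-P} strictly improve \eqref{Inequality-bootstrap}. Hence $T_1=A^{-2}$.

Put $u=\Phi(z)$ and $T=t_0A^{-2}$. By Lemma~\ref{Lemma-normal_form}, $u$ is a smooth solution of \eqref{Equation-gauged} with $\|u\|_{\ell^1}=\tO(h^{1/2})$ and $\|u\|_{H^s}=(1+o(1))\|z\|_{H^s}$. In the $a$-th window we have $|m|=(1+o(1))N|\xi_a|$. Lemmas~\ref{Lemma-chain}~(i), \ref{Lemma-model} and \ref{Lemma-approximate_solution} therefore give
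\[
\|z(0)\|_{H^s}\leq(2^sC_0^{1/2}G+o(1))AN^s+\tO(h^{1/2}).
\]
Using also $R^{-5}=o(A)$ and Jensen's inequality, we get
\[
\|z(T)\|_{H^s}^2\geq A^2N^{2s}\Big(\sum_{j=0}^Gj^{2s}|b_j(t_0)|^2-o(1)\Big)\geq A^2N^{2s}\big((G/2)^{2s}-o(1)\big).
\]
So the proposition holds with $C_1=2^{s+1}C_0^{1/2}$.
\end{proof}

\section{Proofs of Theorems~\ref{Theorem-growth} and \ref{Theorem-time}}\label{Section-proofs}

We may assume that $\epsilon\leq1$. For $G$ and $N$ to be chosen, put $A=\epsilon N^{-s}/(2C_1G)$. If $N$ is sufficiently large in terms of $\alpha,s,G$, and $N\geq2C_1G/\epsilon$, then Proposition~\ref{Proposition-main} applies. After multiplying by a phase, we obtain a smooth solution of \eqref{Equation-main} with $\sup|u|=\tO(h^{1/2})$ and
\begin{equation}\label{Inequality-final}
\|u(0)\|_{H^s}\leq\frac\epsilon2+\tO(h^{1/2}),\qquad\|u(T)\|_{H^s}\geq\frac{G^{s-1}}{2C_1^2}\epsilon,\qquad T\leq\frac{(2C_1G)^2N^{2s}}{\epsilon^2}.
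\end{equation}
The implied constants do not depend on $\epsilon$ or $N$.

\begin{proof}[Proof of Theorem~\ref{Theorem-growth}]
Since $s>1$, we can choose $G$ with $G^{s-1}\epsilon\geq2C_1^2M$. Then we take $N$ so large that \eqref{Inequality-final} holds and both terms $\tO(h^{1/2})$ are at most $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem-time}]
Choose $G$ with $G^{s-1}\geq2C_1^2M$, independently of $\epsilon$, and put
\[
N=\epsilon^{-2/(1-\alpha)-\kappa/(4s)}.
\]
Then $N\geq\epsilon^{-2}$, so \eqref{Inequality-final} holds for small $\epsilon$. Since $h^{1/2}=\epsilon^{1+\kappa(1-\alpha)/(8s)}$, we have $\tO(h^{1/2})=o(\epsilon)$. Moreover, $T\ll\epsilon^{-2-4s/(1-\alpha)-\kappa/2}$. All three inequalities follow when $\epsilon$ is sufficiently small.
\end{proof}

\begin{thebibliography}{CKSTT10}

\bibitem[BG06]{BambusiGrebert}
D.~Bambusi and B.~Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. \textbf{135} (2006), 507--567.

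\bibitem[Bou00]{Bourgain}
J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal. (2000), Special Volume, Part I, 32--56.

\bibitem[BQL14]{BQL}
M.~D. Bustamante, B.~Quinn, and D.~Lucas, \emph{Robust energy transfer mechanism via precession resonance in nonlinear turbulent wave systems}, Phys. Rev. Lett. \textbf{113} (2014), 084502.

\bibitem[Che26a]{ChenHalfWave}
X.~Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem[Che26b]{ChenTorus}
X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem[CDEL04]{CDEL}
M.~Christandl, N.~Datta, A.~Ekert, and A.~J. Landahl, \emph{Perfect state transfer in quantum spin networks}, Phys. Rev. Lett. \textbf{92} (2004), 187902.

\bibitem[CKSTT10]{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

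\bibitem[GG12]{GerardGrellier}
P.~G\'erard and S.~Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE \textbf{5} (2012), 1139--1155.

\bibitem[GK15]{GuardiaKaloshin}
M.~Guardia and V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

\bibitem[LMMT26]{LMMT}
B.~Langella, A.~Maspero, F.~Murgante, and S.~Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.

\bibitem[MMT97]{MMT}
A.~J. Majda, D.~W. McLaughlin, and E.~G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. \textbf{7} (1997), 9--44.

\bibitem[MM24]{MasperoMurgante}
A.~Maspero and F.~Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, arXiv:2408.01097.

\bibitem[OW15]{OhWang}
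T.~Oh and Y.~Wang, \emph{On the ill-posedness of the cubic nonlinear Schr\"odinger equation on the circle}, arXiv:1508.00827.

\bibitem[Thi15]{Thirouin}
J.~Thirouin, \emph{On the growth of high Sobolev norms for certain one-dimensional Hamiltonian PDEs}, arXiv:1506.04181.

\bibitem[Wan60]{Wannier}
G.~H. Wannier, \emph{Wave functions and effective Hamiltonian for Bloch electrons in an electric field}, Phys. Rev. \textbf{117} (1960), 432--439.

\end{thebibliography}
\end{document}
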